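\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\sym}{\mathsf s}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\fk}{f_{\mathrm{KPZ}}}

\begin{document}

\title{The exact $t^{1/3}$ law for finite range asymmetric exclusion in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
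For every irreducible finite range exclusion process on $\Z$ with drift $b\ne0$, at every density $0<\rho<1$, we show that the diffusion coefficient satisfies
$D(t)\sim 2m_2[\rho(1-\rho)]^{2/3}|b|^{4/3}t^{1/3}$, where $m_2$ is the second moment of the KPZ scaling function. The rescaled two-point function converges to that function, together with its second moment. Exact solvability is used only for nearest neighbor jumps.
\end{abstract}

\section{Introduction}

In the exclusion process on $\Z^d$ each particle tries to jump by $z$ at rate $p(z)$, and succeeds if it finds the target site empty. In equilibrium, a small disturbance of the density spreads according to the two-point function $S(x,t)$. The diffusion coefficient $D(t)$ is the variance of this spreading divided by $2t$. When $p$ has a drift, van Beijeren, Kutner and Spohn \cite{BKS} predicted that $D(t)$ grows like $t^{1/3}$ in $d=1$ and like $(\log t)^{2/3}$ in $d=2$.

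Landim, Quastel, Salmhofer and Yau \cite{LQSY} proved the lower bounds $t^{1/4}$ and $(\log t)^{1/2}$, in the sense of Laplace transforms. In $d=2$ the exponent $2/3$ was obtained by Yau \cite{Y}. Moulard \cite{M}, building on \cite{CMT}, has recently found the exact asymptotics for finite range laws with uniaxial asymmetry. This article is about $d=1$.

For nearest neighbor jumps the one-dimensional problem is solved. The scaling form of $S$ was computed by Pr\"ahofer and Spohn \cite{PS} and established for totally asymmetric jumps in \cite{FS,BFP}. Bal\'azs and Sepp\"al\"ainen \cite{BS} proved that $D(t)$ has order $t^{1/3}$ for all nearest neighbor laws with drift. The scaling limit of $S$ for these laws is due to Aggarwal \cite{A} and Landon and Sosoe \cite{LS}.

Once longer jumps are allowed, no exact formulas are available. The best results on $D(t)$ that we know are those of Quastel and Valk\'o \cite{QV1,QV2}: the Laplace transform of $tD(t)$ lies between two multiples of $\lambda^{-7/3}$, and $D(t)\le Ct^{1/3}$. They rest on Sethuraman's comparison of resolvents \cite{S}, which loses a constant factor. Quastel and Sarkar \cite{QS} compare finite range processes with the totally asymmetric one by energy estimates, in order to transfer convergence of the height function to the KPZ fixed point for a class of random initial data. Convergence in law of that kind bears on the weak limit of $S$, but it does not control the second moment. We do not use it.

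Here we prove that $t^{-1/3}D(t)$ converges for every finite range law with drift, and we identify the limit. The idea is to regard the Laplace transform of $tD(t)$ as a function of $p$, with the drift held fixed. After rescaling, these functions form a normal family of holomorphic functions, so it is enough to find their limit on an open set of laws. We use the laws which are convex on each half line. For these the dynamics preserves the order of height functions. As a result, the derivative in the direction of symmetric nearest neighbor jumps is a sum of nonnegative terms. A Harnack inequality then shows that this derivative, raised to any power less than one, dominates the derivatives in all other directions. An analytic function with this property which is constant on the line of nearest neighbor laws must be constant. The argument gives no rate of convergence.

\subsection{The model and main results}

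A jump law is a family $p(z)\ge0$, $1\le|z|\le R$. We write
\[
b(p)=\sum_z zp(z),\qquad \sigma^2(p)=\sum_z z^2p(z),\qquad \check p(z)=p(-z),
\]
and call $p$ irreducible if its support generates the group $\Z$. The process on $\{0,1\}^{\Z}$ has generator
\[
L_pF(\eta)=\sum_{x,z}p(z)\,\eta_x(1-\eta_{x+z})\,[F(\eta^{x,x+z})-F(\eta)],
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. It is started from the invariant Bernoulli measure of density $\rho\in(0,1)$. Put $\chi=\rho(1-\rho)$, $b=b(p)$, $v=(1-2\rho)b$ and
\[
S(x,t)=E[(\eta_x(t)-\rho)(\eta_0(0)-\rho)],\qquad
D(t)=\frac1{2\chi t}\sum_x(x-vt)^2S(x,t).
\]
Recall that $\chi^{-1}S(\cdot,t)$ is the law of a second class particle $X_t$, which has mean $vt$. Thus $2tD(t)=\operatorname{Var}X_t$.

Let $\fk$ be the scaling function of \cite{PS}. It is the even probability density $g_{\rm sc}''/4$, where $g_{\rm sc}(y)$ is the variance of the Baik--Rains distribution with parameter $y$. Let
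\[
m_2=\int y^2\fk(y)\,dy\approx0.5105,\qquad \ell_t=2\chi^{1/3}|bt|^{2/3}.
\]

\begin{theorem}\label{th1}
Let $p$ be an irreducible jump law of finite range with $b\ne0$, and let $0<\rho<1$. Then
\[
\lim_{t\to\infty}t^{-1/3}D(t)=d_*:=2m_2\,\chi^{2/3}|b|^{4/3}.
\]
\end{theorem}

\begin{theorem}\label{th2}
Under the same assumptions, for every continuous $\phi$ with $|\phi(y)|\le C(1+y^2)$,
\[
\lim_{t\to\infty}\frac1\chi\sum_x\phi\Big(\frac{x-vt}{\ell_t}\Big)S(x,t)=\int\phi(y)\fk(y)\,dy .
\]
\end{theorem}

If the support of $p$ generates $r\Z$, the process splits into $r$ independent copies of an irreducible one, and the limit in Theorem \ref{th1} becomes $r^{2/3}d_*$. So all finite range laws with drift are covered. By reflection we assume $b>0$ from now on.

We use two facts about laws with $R=1$ and $p(1)>p(-1)>0$.
\begin{itemize}
\item[(N1)] $E\phi((X_t-vt)/\ell_t)\to\int\phi\fk$ for smooth $\phi$ of compact support. This is the convergence of the two-point function, obtained in \cite{LS} from the limit theorem of \cite{A} by the argument of \cite{BFP}.
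\item[(N2)] $E|X_t-vt|^r\le Ct^{2r/3}$ for $1\le r<3$ and $t\ge1$ \cite{BS}.
\end{itemize}
By uniform integrability they imply both theorems for these laws.

Let $\tau_x$ denote translation and let $\lla F_1,F_2\rra=\sum_x\operatorname{Cov}(\tau_xF_1,F_2)$. The degree two part of the current is
\[
w_p=-\sum_z zp(z)(\eta_0-\rho)(\eta_z-\rho).
\]
In our normalization the Green--Kubo formula \cite{LOY,LQSY,QV1} reads
\begin{equation}\label{gk}
tD(t)=\frac{\sigma^2(p)}2\,t+\frac{V(t)}{2\chi},\qquad
V(t)=2\int_0^t(t-s)\lla w_p,e^{sL_p}w_p\rra\,ds .
\end{equation}
Hence, for $\lambda>0$,
\[
G(\lambda,p):=\chi\lambda^2\int_0^\infty e^{-\lambda t}\,tD(t)\,dt
=\frac{\chi\sigma^2(p)}2+\lla w_p,(\lambda-L_p)^{-1}w_p\rra .
\]
The main step is to find the exact asymptotics of this resolvent.

\begin{lemma}\label{main}
Under the assumptions of Theorem \ref{th1},
\[
\lim_{\lambda\downarrow0}\lambda^{1/3}G(\lambda,p)=G_*:=\chi\,\Gamma(7/3)\,d_* .
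\]
\end{lemma}

For the nearest neighbor laws above this follows from (N1) and (N2).

\begin{proof}[Proof of Theorem \ref{th1} from Lemma \ref{main}]
The function $V(t)$ is the limit, as $n\to\infty$, of $(2n+1)^{-1}$ times the second moment of $\sum_{|x|\le n}\int_0^t\tau_xw_p(\eta(s))\,ds$. So $V(t)\le Ct^2$, and by stationarity
\begin{equation}\label{sub}
\big|V(t)^{1/2}-V(s)^{1/2}\big|\le V(|t-s|)^{1/2}.
\end{equation}
The lemma says that $\int_0^\infty e^{-\lambda t}V(t)\,dt\sim2G_*\lambda^{-7/3}$. Averaging $V(t)\le2V(s)+2V(t-s)$ over $s\in[0,t]$ gives
\[
V(t)\le 4e\,t^{-1}\int_0^\infty e^{-s/t}V(s)\,ds .
\]
Therefore
\begin{equation}\label{Vup}
V(t)\le C(1+t)^{4/3}.
\end{equation}
By \eqref{sub} and \eqref{Vup}, the square root of $V_T(t)=T^{-4/3}V(Tt)$ has increments bounded by $C(|t-s|+1/T)^{2/3}$. Thus every sequence $T\to\infty$ has a subsequence along which $V_T$ converges locally uniformly. By dominated convergence the limit has Laplace transform $2G_*\lambda^{-7/3}$, so it equals $2\chi d_*t^{4/3}$. Take $t=1$ and use \eqref{gk}.
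\end{proof}

\section{Height functions and a resolvent identity}

We work on the ring $\Z/N\Z$ with
\[
N=\lceil\lambda^{-2}\rceil ,
\]
and $\la\cdot\ra$ denotes expectation under the Bernoulli measure on the ring. The numbers $b,\rho,R$ are fixed and $\lambda$ is small. Constants never depend on $\lambda$ or $N$. The rates $p(z)$ are now allowed to be complex.

A height function is a map $h:\Z\to\Z$ such that $\eta_x=h(x-1)-h(x)$ is $N$-periodic with values in $\{0,1\}$. A jump from $x$ to $y>x$ adds one to $h$ on $\{x,\dots,y-1\}+N\Z$, and the reverse jump subtracts one. Denote the result of a jump from $x$ to $y$ by $h^{x,y}$, and put
\[
L_{x,y}F(h)=\eta_x(1-\eta_y)[F(h^{x,y})-F(h)],\qquad
L_p=\sum_{x=1}^N\sum_zp(z)L_{x,x+z}.
\]
On functions of $\eta$ this is the generator on the ring, and $\la u_1L_pu_2\ra=\la u_2L_{\check p}u_1\ra$.

The function $H(h)=\sum_{x=1}^Nh(x)$ changes by $y-x$ in a jump from $x$ to $y$. Our operators act on the finite dimensional space $\F$ of functions $cH+u$, where $c$ is a constant and $u$ is a function of $\eta$. Let $W_p=\sum_{x=1}^N\tau_xw_p$. Direct computation gives
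\begin{equation}\label{LH}
L_pH=W_p+b(p)\,\cN,\qquad W_{\check p}=-W_p,
\end{equation}
where $\cN=N\chi+(1-2\rho)\sum_x(\eta_x-\rho)$ depends only on the number of particles.

A \emph{window} is an interval $I$ of at most $N/2$ sites, considered modulo $N$. We write $I^\circ=\{y:\ y,y+1\in I\}$ and $I_x=\{x,\dots,x+R\}$. The \emph{$I$-fiber} of $h$ is the set of height functions reachable from $h$ by jumps within $I$. Its points correspond one to one to the arrangements in $I$ of the particles which $h$ has there, and they all have the same Bernoulli weight. Let $E_IF$ be the average of $F$ over the fiber, and let $\osc_IF$ be the largest value of $|F(h')-F(h'')|$ on it. For $F\in\F$, both $(1-E_I)F$ and $\osc_IF$ are functions of $\eta$.

An operator is \emph{local in $I$} if it acts on each $I$-fiber by a matrix whose entries depend only on the occupation variables in $I$. Operators which are local in disjoint windows commute.

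With $\nabla_x=L_{x,x+1}$, define on $\F$
\[
\E(F_1,F_2)=\sum_{x=1}^N\la\nabla_xF_1\,\nabla_xF_2\ra,\qquad
\cO(F_1,F_2)=\sum_{x=1}^N\la\osc_{I_x}F_1\,\osc_{I_x}F_2\ra,
\]
and $\E(F)=\E(\bar F,F)$. Note that $\E(H)=N\chi$. Fibers are connected by nearest neighbor jumps. Hence for every window $J$, with a constant depending on $|J|$,
\begin{equation}\label{osc}
\sum_{x=1}^N\la(\osc_{J+x}F)^2\ra\le C\E(F),\qquad
\cO(F_1,F_2)\le C\E(F_1)^{1/2}\E(F_2)^{1/2}.
\end{equation}

Let $\mathbf 1_z$ be the unit mass at $z$, and $\sym=\mathbf 1_1+\mathbf 1_{-1}$. The next lemma is a local form of the sector condition for mean zero exclusion. The decomposition into cycles is taken from \cite{V}.

\begin{lemma}\label{sector}
For each complex $q$ with $b(q)=0$ there is a bilinear form $\B_q$ on $\F$, linear in $q$, such that
\begin{equation}\label{Bbound}
|\B_q(F_1,F_2)|\le C|q|\,\cO(F_1,F_2),\qquad \B_\sym=\E,
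\end{equation}
and, for $F\in\F$ and functions $u$ of $\eta$,
\[
\B_q(u,F)=-\la uL_qF\ra,\quad \B_q(H,u)=\la W_qu\ra,\quad \B_q(H,H)=\tfrac12N\chi\sigma^2(q).
\]
\end{lemma}

\begin{proof}
The laws $\mathbf 1_z+|z|\mathbf 1_{-\operatorname{sgn}z}$ with $z\ne-1$ form a basis of $\{q:b(q)=0\}$, so we may take $q$ to be one of them. Then $L_q=\sum_xK_x$, where $K_x$ is the sum of the $L_{y,y'}$ along the oriented cycle on $\{x,\dots,x+|z|\}$ made of one step $z$ and $|z|$ unit steps back.

On an $I_x$-fiber the transpose of $L_{y,y'}$ is $L_{y',y}+\eta_{y'}-\eta_y$. The extra terms cancel around the cycle. So the transpose of $K_x$ is the operator of the reversed cycle, and these transposes add up to $L_{\check q}$. In particular $K_x$ has zero row and column sums. Define
\[
\B_q(F_1,F_2)=-\sum_x\big\la E_{I_x}[F_1K_xF_2]\big\ra .
\]
The fiber average does not change if constants are added to $F_1$ and $F_2$. It is therefore a function of $\eta$, bounded by $C\osc_{I_x}F_1\osc_{I_x}F_2$. This gives the bound in \eqref{Bbound}.

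The formulas for $\B_\sym$ and $\B_q(u,F)$ follow from the definition. By transposition and \eqref{LH}, $\B_q(H,u)=-\la uL_{\check q}H\ra=\la W_qu\ra$. Finally,
\[
-E_{I_x}[HK_xH]=\tfrac12E_{I_x}[K_xH^2-2HK_xH],
\]
and the last bracket is the sum of $(y'-y)^2\eta_y(1-\eta_{y'})$ along the cycle.
\end{proof}

Let $\cP$ be the set of nonnegative irreducible laws with range at most $R$ and drift $b$. Let $\U$ be the set of complex $p$ with drift $b$ for which there is $c>0$ such that
\begin{equation}\label{coer}
\re\la\bar u\,(-L_pu)\ra\ge c\,\E(u)
\end{equation}
for all $N\ge2R+2$ and all functions $u$ of $\eta$.

For $p\in\cP$ the left side equals $\frac14\sum_{x,z}p(z)\la|u(\eta^{x,x+z})-u(\eta)|^2\ra$. By irreducibility, the exchange of two neighboring sites is a product of boundedly many nearby exchanges of pairs $y,y+z$ with $p(z)>0$. Hence $\cP\subset\U$. The set $\U$ is convex. By \eqref{osc} and \eqref{Bbound} it is open in the complex affine space $\{b(p)=b\}$, and $c$ can be chosen locally uniformly. If $p$ satisfies \eqref{coer}, so does $\check p$.

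For $p\in\U$ we can therefore define
\[
u_p=(\lambda-L_p)^{-1}W_p,\qquad g_p=H+u_p,\qquad f_p=H+u_{\check p},
\]
and the holomorphic function
\[
G_N(\lambda,p)=\tfrac12\chi\sigma^2(p)+N^{-1}\la W_pu_p\ra .
\]
The functions $g_p$ and $f_p$ play the role of the corrected coordinates of homogenization theory, for the process and for its time reversal.

The ring is large enough not to matter. Let $p\in\cP$, let $\phi$ be a local function of mean zero, and let $\xi\in2\pi\Z/N$. Consider
\begin{equation}\label{corr}
\sum_xe^{i\xi x}E[\phi(\eta(0))\,\tau_x\phi(\eta(t))]
\end{equation}
on the ring and on $\Z$. Both versions are bounded uniformly in $t$, by Schwarz's inequality and stationarity. In the graphical construction, for $r\ge C(1+t)$, the value $\phi(\eta(t))$ is determined by the initial data and clocks within distance $r$, except with probability $Ce^{-cr}$. So the two versions differ by at most $Ce^{-cN}$ for $t\le cN$. Taking $\phi=w_p$ and $\xi=0$, we get
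\begin{equation}\label{ring}
|G_N(\lambda,p)-G(\lambda,p)|\le C\lambda^{-1}e^{-c\lambda N}\longrightarrow0,\qquad p\in\cP .
\end{equation}

Our reference law is the nearest neighbor law $p_0=b\mathbf 1_1+\sym$. The bound in the next lemma is a complex version of the comparison in \cite{S,QV1}.

\begin{lemma}\label{ident}
For $p,p'\in\U$,
\begin{equation}\label{diff}
G_N(\lambda,p)-G_N(\lambda,p')=N^{-1}\B_{p-p'}(f_{p'},g_p).
\end{equation}
Moreover, uniformly for $p$ in a compact subset of $\U$,
\begin{equation}\label{apriori}
|G_N(\lambda,p)|+N^{-1}\E(g_p)+N^{-1}\E(f_p)\le C\lambda^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q=p-p'$. Since $L_qH=W_q$,
\begin{equation}\label{res}
(\lambda-L_{p'})(u_p-u_{p'})=L_qg_p .
\end{equation}
Together with $(\lambda-L_{\check p'})u_{\check p'}=-W_{p'}$, this gives
\[
\B_q(u_{\check p'},g_p)=-\la u_{\check p'}L_qg_p\ra=\la W_{p'}(u_p-u_{p'})\ra .
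\]
Adding $\B_q(H,g_p)=\frac12N\chi\sigma^2(q)+\la(W_p-W_{p'})u_p\ra$ yields \eqref{diff}.

By \eqref{ring} and the nearest neighbor case of Lemma \ref{main}, $G_N(\lambda,p_0)\le C\lambda^{-1/3}$. By \eqref{coer},
\[
c\,\E(u_{p_0})\le\la W_{p_0}u_{p_0}\ra\le NG_N(\lambda,p_0).
\]
Hence $\E(g_{p_0})\le CN\lambda^{-1/3}$. For general $p$ put $d=u_{p_0}-u_p$. By \eqref{res}, $(\lambda-L_p)d=L_{p_0-p}\,g_{p_0}$. Multiplying by $\bar d$ and taking expectations,
\[
c\,\E(d)\le|\B_{p_0-p}(\bar d,g_{p_0})|\le C\E(d)^{1/2}\E(g_{p_0})^{1/2}.
\]
This bounds $\E(g_p)$. The same argument for $\check p$ bounds $\E(f_p)$, because $\la W_{\check p_0}u_{\check p_0}\ra=\la W_{p_0}u_{p_0}\ra$. The bound on $G_N$ then follows from \eqref{diff} with $p'=p_0$.
\end{proof}

Let $\partial_q$ denote the derivative with respect to $p$ in a direction $q$ of zero drift. From \eqref{diff} and \eqref{Bbound},
\begin{equation}\label{deriv}
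|\partial_qG_N(\lambda,p)|\le C|q|\,N^{-1}\cO(f_p,g_p),\qquad
\partial_\sym G_N(\lambda,p)=N^{-1}\E(f_p,g_p).
\end{equation}

\section{Removal of the long jumps}

Every real $p$ can be written uniquely as
\begin{equation}\label{cone}
p(\pm z)=\sum_{r=z}^Rc_r^\pm\,(r+1-z),\qquad1\le z\le R .
\end{equation}
The coefficients are second differences of $p$. Let $\K$ be the set of laws with drift $b$ for which all $c_r^\pm\ge0$ and both $c_1^\pm>0$. This is a convex subset of $\cP$. It contains $p_0$, and it has nonempty interior in the real affine space $\{b(p)=b\}$. Since $\U$ is connected, a holomorphic function on $\U$ which is constant on $\K$ is constant.

On $\K$ the second quantity in \eqref{deriv} controls the first. The following lemma is proved in Section \ref{sec4}.

\begin{lemma}\label{key}
Let $m=(R+1)^2$, let $k\ge1$ be an integer, and let $\K'\subset\K$ be compact. There is $C_k$ such that for all sufficiently small $\lambda$, all $p\in\K'$ and all $0<t\le1/k$,
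\[
\cO(f_p,g_p)\le C_k\big[t^{-m}\,\E(f_p,g_p)+t^k\,N\lambda^{-1/3}\big].
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{main}]
By \eqref{apriori} and Montel's theorem, the functions
\[
\Phi_\lambda(p)=\lambda^{1/3}G_N(\lambda,p)
\]
form a normal family on $\U$. Let $\Phi$ be a locally uniform limit along a sequence $\lambda\downarrow0$. In view of \eqref{ring}, it suffices to show that $\Phi\equiv G_*$.

We know that
\begin{equation}\label{line}
\Phi(p_0+\alpha\sym)=G_*,\qquad -1<\alpha<1,
\end{equation}
since these are nearest neighbor laws with drift $b$. Derivatives also converge, so \eqref{deriv} and Lemma \ref{key} give
\begin{equation}\label{ineq}
|\partial_q\Phi(p)|\le C_k|q|\,\big[t^{-m}|\partial_\sym\Phi(p)|+t^k\big],\qquad p\in\K',\quad 0<t\le1/k .
\end{equation}

Fix $p_1\in\K$ and let $q=p_1-p_0$. The laws $p_0+\alpha\sym+\delta q$ with $|\alpha|\le\frac12$ and $0\le\delta\le\frac14$ form a compact subset of $\K$. The function
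\[
\Psi(\alpha,\delta)=\Phi(p_0+\alpha\sym+\delta q)-G_*
\]
is holomorphic near the origin, and by \eqref{line} it vanishes for $\delta=0$.

Suppose that it does not vanish identically there. Then $\Psi=\delta^n\psi$ for some $n\ge1$, where $\psi$ is holomorphic and $\psi(\cdot,0)\not\equiv0$. Choose a small real $\alpha$ with $\psi(\alpha,0)\ne0$. For small $\delta>0$,
\[
|\partial_\delta\Psi(\alpha,\delta)|\ge c\,\delta^{n-1},\qquad
|\partial_\alpha\Psi(\alpha,\delta)|\le C\delta^n .
\]
Apply \eqref{ineq} with $k=2mn$ and $t=\delta^{1/(2m)}$. We obtain
\[
c\,\delta^{n-1}\le C(\delta^{n-1/2}+\delta^n),
\]
which is false for small $\delta$.

Thus $\Phi(p_0+\delta q)=G_*$ for small $\delta$. By analyticity along the segment from $p_0$ to $p_1$, we get $\Phi(p_1)=G_*$. So $\Phi=G_*$ on $\K$, and therefore on $\U$.
\end{proof}

The proof shows that $\Phi_\lambda\to G_*$ locally uniformly on $\U$, so $\partial_\sym\Phi_\lambda\to0$ locally uniformly. Use Lemma \ref{key} with $k=1$, and let first $\lambda$ and then $t$ tend to zero. This gives
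\begin{equation}\label{small}
\lambda^{1/3}N^{-1}\cO(f_p,g_p)\longrightarrow0\qquad\text{uniformly on compact subsets of }\K .
\end{equation}

\section{Monotonicity and a Harnack inequality}\label{sec4}

This section contains the proof of Lemma \ref{key}. Write $h\le h'$ if the two height functions have the same number of particles and $h(x)\le h'(x)$ for all $x$. A real function in $\F$ is \emph{increasing} if it is nondecreasing for this order. Examples are $H$ and $\pm\cN$. An operator is \emph{monotone} if it maps increasing functions to increasing functions. Sums, products, positive multiples and limits of monotone operators are monotone.

For a window $J$ let
\[
M_J^+=\sum_{x,y\in J,\ x<y}L_{x,y},\qquad M_J^-=\sum_{x,y\in J,\ x>y}L_{x,y}.
\]
Two sites at distance $z\le r$ lie in exactly $r+1-z$ windows with $r+1$ sites. So \eqref{cone} means that
\begin{equation}\label{dec}
L_p=\sum_{r=1}^R\ \sum_{|J|=r+1}\big(c_r^+M_J^++c_r^-M_J^-\big).
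\end{equation}
For two sites, $1+M^\pm_{\{y,y+1\}}$ is composition with a map $\pi_y^\pm$, which moves a particle across the bond in the given direction when this is possible. The maps $\pi_y^+$ and $\pi_y^-$ replace $h(y)$ by
\[
\min\{h(y-1),\,h(y+1)+1\}\qquad\text{and}\qquad\max\{h(y-1)-1,\,h(y+1)\}
\]
respectively, so they preserve the order. This is the familiar monotonicity of the nearest neighbor process. For long jumps we attach clocks to pairs formed by a labeled particle and a labeled hole.

\begin{lemma}\label{mono}
The operators $M_J^\pm+|J|^2$ are monotone.
\end{lemma}

\begin{proof}
The map $h(x)\mapsto-h(-x-1)$ reverses the order and the direction of jumps, so it is enough to treat $M_J^+$. We may assume that the ring contains both particles and holes. For $i,j\in\Z$ let
\[
U_{ij}(h)=\{y\in\Z:\ h(y)\le i,\ h(y)+y<j\}.
\]
The function $h$ drops by one at each particle, and $h(y)+y$ rises by one at each hole. Hence $U_{ij}(h)=\{y:x_i\le y<y_j\}$, where $x_i=\min\{y:h(y)\le i\}$ enumerates the particles and $y_j=\min\{y:h(y)+y\ge j\}$ enumerates the holes.

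If $U_{ij}(h)\subset J^\circ$, let $\theta_{ij}h$ be $h$ raised by one on $U_{ij}(h)+N\Z$. Otherwise let $\theta_{ij}h=h$. Then
\[
M_J^+F(h)=\sum_{i,j}[F(\theta_{ij}h)-F(h)],
\]
and $\theta_{ij}h\ne h$ for at most $|J|^2/4$ pairs.

Each $\theta_{ij}$ preserves the order. Indeed, let $h\le h'$. If $U_{ij}(h)\not\subset J^\circ$, then $\theta_{ij}h=h\le h'\le\theta_{ij}h'$. If $U_{ij}(h)\subset J^\circ$, then also $U_{ij}(h')\subset U_{ij}(h)\subset J^\circ$. Every $y\in U_{ij}(h)$ with $h(y)=h'(y)$ belongs to $U_{ij}(h')$, so again $\theta_{ij}h\le\theta_{ij}h'$.

Let $A$ be the set of pairs which move $h$ or $h'$, so that $|A|\le|J|^2$. At both $h$ and $h'$,
\[
(M_J^++|J|^2)F=\sum_{(i,j)\in A}F\circ\theta_{ij}+(|J|^2-|A|)F,
\]
and the right side is nondecreasing if $F$ is increasing.
\end{proof}

From now on $p\in\K'$, $L=L_p$ and $g=g_p$. By Lemma \ref{mono}, $L$ generates a monotone semigroup, and so does every partial sum of \eqref{dec}. By \eqref{LH},
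\begin{equation}\label{geq}
(\lambda-L)g=\lambda H-b\cN .
\end{equation}
Consequently the functions
\begin{equation}\label{grep}
g=\lambda\int_0^\infty e^{-\lambda s}e^{sL}H\,ds-\frac{b\cN}\lambda,\qquad
g-e^{-\lambda t}e^{tL}g=\int_0^te^{-\lambda s}e^{sL}(\lambda H-b\cN)\,ds
\end{equation}
are increasing. The same argument for $\check p$ shows that $f_p$ is increasing.

Fix $I=I_x$ and write $L=L'+L''$, where $L'$ consists of the terms of \eqref{dec} whose window is disjoint from $I$. Then $L'$ commutes with all operators local in $I$, and $L''$ has a bounded number of terms. An \emph{edge} of an $I$-fiber is a pair $\epsilon=(h,h^{y,y+1})$ of its points, with $y\in I^\circ$, $\eta_y=1$ and $\eta_{y+1}=0$. We write $\nabla_\epsilon F=F(h^{y,y+1})-F(h)$. For increasing $F$, on each fiber,
\begin{equation}\label{edges}
\nabla_\epsilon F\ge0,\qquad \osc_IF\le\sum_\epsilon\nabla_\epsilon F .
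\end{equation}

\begin{lemma}\label{harnack}
For $0<t\le1$, on every $I$-fiber and for every edge $\epsilon$ of that fiber,
\[
\osc_I\big(e^{tL'}g\big)\le Ct^{-m}\,\nabla_\epsilon g .
\]
\end{lemma}

\begin{proof}
Let $QF=\sum_{y\in I^\circ}(F\circ\pi_y^++F\circ\pi_y^-)$ and $c=\min\{c_1^+,c_1^-\}$. By Lemma \ref{mono} there is a constant $a$ such that $L''+a-cQ$ is monotone. Hence
\[
e^{t(L+a)}-e^{t(L'+cQ)}=\int_0^te^{(t-s)(L+a)}\,(L''+a-cQ)\,e^{s(L'+cQ)}\,ds
\]
is monotone. Let $F=e^{tL'}g$, which is increasing. Using \eqref{grep} and $QL'=L'Q$, we get for $\epsilon=(h,h')$
\begin{equation}\label{words}
\nabla_\epsilon g\ \ge\ e^{-(\lambda+a)t}\,\nabla_\epsilon\big(e^{ctQ}F\big)
=e^{-(\lambda+a)t}\sum_{n\ge0}\frac{(ct)^n}{n!}\sum_\omega\big[F(\omega h')-F(\omega h)\big].
\end{equation}
Here $\omega$ runs over the words of length $n$ in the maps $\pi_y^\pm$, $y\in I^\circ$. All the terms are nonnegative.

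We claim that for every edge $\epsilon'$ of the same fiber, some word of length at most $m$ maps $\epsilon$ to $\epsilon'$. Code a pair of points of the fiber by a string indexed by $I$. Write $0$ or $1$ where the two occupation variables agree, $A$ where only the first is occupied, and $B$ where only the second is. An edge has one $A$, followed immediately by one $B$. Any two edges of the fiber contain the same letters.

Two distinct letters at $y,y+1$, other than the pair $\{A,B\}$, are exchanged by applying one of $\pi_y^\pm$ to both points. Since $A$ precedes $B$ in both $\epsilon$ and $\epsilon'$, we can sort the first string into the second by at most $|I|^2=m$ such exchanges. This proves the claim.

Keeping only this word in \eqref{words} gives $\nabla_{\epsilon'}F\le Ct^{-m}\nabla_\epsilon g$. Sum over $\epsilon'$ and use \eqref{edges}.
\end{proof}

Lemma \ref{harnack} bounds the oscillation only after the exterior of $I$ has evolved for a time $t$. To return to time zero we extrapolate, using smoothness in $t$. Let $\|\cdot\|$ be the $L^2$ norm of the Bernoulli measure, and let $I^{(k)}$ be the set of sites within distance $kR$ of $I$.

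\begin{lemma}\label{smooth}
For $k\ge1$ and $0<t\le1$,
\[
\big\|\osc_I\big((1-e^{tL'})^kg\big)\big\|\le C_kt^k\big(1+\|\osc_{I^{(k)}}g\|\big).
\]
\end{lemma}

\begin{proof}
We first show by induction that
\begin{equation}\label{ind}
(L')^k(1-E_I)g=B_kg+\psi_k ,
\end{equation}
where $B_k$ is local in $I^{(k)}$ with $B_k1=0$, and $\psi_k$ is a function of the occupation variables in $I^{(k)}$. The entries of $B_k$ and the values of $\psi_k$ are bounded by $C_k$.

Start from $B_0=1-E_I$ and $\psi_0=0$. By \eqref{geq}, $L'g=\lambda g-L''g-\lambda H+b\cN$. Also $B_k\cN=0$. So we can take
\[
B_{k+1}=[L',B_k]-B_kL''+\lambda B_k,\qquad \psi_{k+1}=L'\psi_k-\lambda B_kH .
\]
Only the boundedly many terms of $L'$ whose window meets $I^{(k)}$ contribute to $[L',B_k]$ and to $L'\psi_k$. Since $B_k1=0$, the function $B_kH$ is bounded and depends only on the occupation variables in $I^{(k)}$. This proves \eqref{ind}. In particular,
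\[
|B_kg+\psi_k|\le C_k(1+\osc_{I^{(k)}}g).
\]

On functions of $\eta$, the semigroup $e^{sL}$ is an $L^2$ contraction and $\|L''\|\le C$. Hence $\|e^{sL'}\|\le e^{Cs}$. As $E_I$ commutes with $L'$,
\[
(1-E_I)(1-e^{tL'})^kg=\Big(-\int_0^te^{sL'}\,ds\Big)^k(B_kg+\psi_k).
\]
The lemma follows, because $\|\osc_IF\|\le C\|(1-E_I)F\|$ for every $F\in\F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Write $f=f_p$ and $r_I=(1-e^{tL'})^kg$. The binomial formula gives
\[
g=\sum_{j=1}^k(-1)^{j-1}\binom kje^{jtL'}g+r_I .
\]
Since $jt\le1$, Lemma \ref{harnack} shows that on every fiber with more than one point
\[
\osc_Ig\le C_kt^{-m}\min_\epsilon\nabla_\epsilon g+\osc_Ir_I .
\]
Multiply by $\osc_If$ and apply \eqref{edges} to $f$. We obtain
\[
\osc_If\,\osc_Ig\le C_kt^{-m}\sum_\epsilon\nabla_\epsilon f\,\nabla_\epsilon g+\osc_If\,\osc_Ir_I ,
\]
which also holds trivially on fibers with one point.

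The sum over edges is at most $2^{|I|}E_I\big[\sum_{y\in I^\circ}\nabla_yf\,\nabla_yg\big]$, all terms being nonnegative. Take expectations and sum over $I=I_x$, $1\le x\le N$. By Schwarz's inequality, Lemma \ref{smooth} and \eqref{osc},
\[
\cO(f,g)\le C_kt^{-m}\E(f,g)+C_kt^k\,\E(f)^{1/2}\big(N+\E(g)\big)^{1/2}.
\]
By \eqref{apriori} the last term is at most $C_kt^kN\lambda^{-1/3}$.
\end{proof}

This completes the proof of Theorem \ref{th1}.

\section{The two-point function}

We now prove Theorem \ref{th2}. Monotonicity lets us dominate the Fourier modes of the density by the function $H$, so that \eqref{small} applies to them too.

Fix $\kappa\in\R$ and let $\xi$ be a point of $2\pi\Z/N$ closest to $\kappa\lambda^{2/3}$. Put
\[
Z=\sum_{x=1}^Ne^{i\xi x}(\eta_x-\rho),\qquad \zeta=\lambda+iv\xi,\qquad
\Theta_\lambda(p)=\frac\lambda{\chi N}\big\la\bar Z\,(\zeta-L_p)^{-1}Z\big\ra .
\]
By \eqref{coer}, $\Theta_\lambda$ is holomorphic on $\U$ and $|\Theta_\lambda|\le1$.

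\begin{lemma}\label{fourier}
For every $p\in\U$, $\Theta_\lambda(p)-\Theta_\lambda(p_0)\to0$ as $\lambda\downarrow0$.
\end{lemma}

\begin{proof}
By Montel's theorem and the identity theorem, it suffices to consider $p\in\K$. Let $y=(\zeta-L_p)^{-1}Z$ and $\check y=(\zeta-L_{\check p})^{-1}\bar Z$. For $q$ of zero drift,
\begin{equation}\label{dtheta}
\partial_q\Theta_\lambda(p)=-\frac\lambda{\chi N}\,\B_q(\check y,y).
\end{equation}

If $h\le h'$, summation by parts gives $|Z(h')-Z(h)|\le|\xi|\,[H(h')-H(h)]$. So $|\xi|H-\re(\beta e^{-iv\xi t}Z)$ is increasing whenever $|\beta|=1$. Apply the monotone operator $e^{-\lambda t}e^{tL_p}$ and integrate over $t>0$. By \eqref{grep}, the function $|\xi|\lambda^{-1}g_p-\re(\beta y)$ is increasing. Since $\beta$ is arbitrary,
\[
|y(h')-y(h)|\le|\xi|\lambda^{-1}[g_p(h')-g_p(h)],\qquad h\le h' .
\]
Every fiber has a least element, so $\osc_Iy\le2|\xi|\lambda^{-1}\osc_Ig_p$. In the same way, $\osc_I\check y\le2|\xi|\lambda^{-1}\osc_If_p$.

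Now \eqref{dtheta}, \eqref{Bbound} and $|\xi|\le C\lambda^{2/3}$ give
\[
|\partial_q\Theta_\lambda(p)|\le C|q|\,\lambda^{1/3}N^{-1}\cO(f_p,g_p).
\]
By \eqref{small} this tends to zero uniformly on compact subsets of $\K$. Integrate along the segment from $p_0$ to $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $p\in\cP$. The comparison \eqref{corr} with $\phi=\eta_0-\rho$ gives
\[
\Theta_\lambda(p)=\lambda\int_0^\infty e^{-\lambda t}\,E\,e^{i\xi(X_t-vt)}\,dt+o(1).
\]
Replacing $\xi$ by $\kappa\lambda^{2/3}$ costs $O(1/(N\lambda))=o(1)$, since $E|X_t-vt|\le C(1+t)$. Define
\[
\varphi^p_T(t)=E\exp\big\{i\kappa T^{-2/3}(X_{Tt}-vTt)\big\}.
\]
For $\mu>0$, Lemma \ref{fourier} with $\lambda=\mu/T$ and with $\kappa\mu^{-2/3}$ in place of $\kappa$ shows that
\begin{equation}\label{lap}
\lim_{T\to\infty}\int_0^\infty e^{-\mu t}\big[\varphi_T^p(t)-\varphi_T^{p_0}(t)\big]\,dt=0 .
\end{equation}

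For fixed $T$, the function $\varphi^p_T$ is a limit of autocorrelation functions. These belong to the processes $(\chi N)^{-1/2}e^{-iv\xi Tt}Z(\eta(Tt))$, where now $N\to\infty$ and $\xi\to\kappa T^{-2/3}$. The processes have unit variance, and their covariances depend only on time differences. Schwarz's inequality, \eqref{gk} and \eqref{Vup} therefore give
\begin{align*}
|\varphi^p_T(t)-\varphi^p_T(s)|^2&\le2-2\re\varphi^p_T(|t-s|)\\
&\le\kappa^2T^{-4/3}\operatorname{Var}X_{T|t-s|}\le C(|t-s|+1/T)^{4/3}.
\end{align*}
So every sequence $T\to\infty$ has a subsequence along which $\varphi_T^p-\varphi_T^{p_0}$ converges locally uniformly to a bounded continuous function. By \eqref{lap} this function is zero.

Taking $t=1$, we conclude that $(X_T-vT)/\ell_T$ has the same limit law for $p$ as for $p_0$, namely $\fk(y)\,dy$. By Theorem \ref{th1} its second moment converges to $m_2$. Hence the squares are uniformly integrable, and the convergence extends to all continuous $\phi$ of at most quadratic growth.
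\end{proof}

\end{document}
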